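\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\UN}{\mathrm{U}(N)}
\newcommand{\SUN}{\mathrm{SU}(N)}
\newcommand{\bl}{\boldsymbol{\lambda}}

\begin{document}

\title[Eigenvalues of words in random matrices]{On the eigenvalues of words in random permutation and unitary matrices}
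\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalues of a random permutation matrix escape the universal laws of random matrix theory. We show that these laws hold for every word, other than a proper power, in independent Haar unitary matrices and Ewens permutation matrices in generic position, unless the word reduces to a single permutation matrix. On any subset of the circle of small but fixed measure, the whole configuration of eigenvalues is close in total variation to that of a Haar matrix with the same determinant. For words in Haar matrices the error is $O(1/N)$. In particular the local limit is the sine process, linear statistics of bounded variation are asymptotically Gaussian, and different words have independent limits.
\end{abstract}

\section{Introduction}

This paper concerns the universality of eigenvalue statistics for products of random unitary matrices in which the same factor may occur many times. The two basic ensembles of unitary matrices behave in opposite ways. The eigenvalues of a Haar matrix (the CUE) converge locally to the sine process and have Gaussian linear statistics \cite{DS,DE}. For a permutation matrix with the Ewens distribution, Ben Arous and Dang \cite{BD} proved that smooth linear statistics have non-Gaussian, infinitely divisible limits, and that Gaussian limits such as Wieand's \cite{Wie} require rougher test functions. They attribute this failure of universality to eigenvectors localized on short cycles.

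Words in independent matrices, the basic objects of free probability, are a natural test of how far each behavior extends. A word in permutation matrices is again a permutation matrix, and its short cycles are described in \cite{Nica,KM}. For a word in Haar matrices, the traces of fixed powers are asymptotically Gaussian \cite{MSS} and their moments have expansions in $1/N$ \cite{MP}. These are results on the global scale. On the scale of the eigenvalue spacing, universality is known for several Hermitian models built from more than one matrix (see for instance \cite{CL}, \cite{FG} or \cite{HHW}). To our knowledge it has not been proved for words, apart from special ones, such as the commutator, whose law is explicit. We will prove it for all words that are not proper powers, in a form much stronger than convergence to the sine process. We will also see that the behavior found in \cite{BD} disappears once a permutation matrix is combined with a matrix in generic position.

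Let us fix the notation. We write $\T=\mathbb R/\mathbb Z$, and $|E|$ for the Lebesgue measure of $E\subset\T$. If $U\in\UN$ has eigenvalues $e^{2i\pi\varphi_j(U)}$, we set
\begin{equation}
\Xi_E(U)=\sum_{j:\,\varphi_j(U)\in E}\delta_{\varphi_j(U)},\qquad I_U(f)=\sum_{j=1}^Nf(\varphi_j(U)).
\end{equation}
Let $A_1,\dots,A_k$ be independent random elements of $\UN$, called the \emph{letters}. A letter is \emph{Haar} if its law is the Haar measure of $\UN$ for every $N$. We fix words $w_1,\dots,w_r$ in the free group on $x_1,\dots,x_k$ and put
\begin{equation}
W_i=w_i(A_1,\dots,A_k).
\end{equation}
A list of words is \emph{admissible} if no member is trivial or a proper power, and no member is conjugate to another member or to the inverse of another member. Our assumptions are the following.
\begin{itemize}
\item[(A1)] With at most one exception, the law of each letter is invariant under conjugation by $\UN$.
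\item[(A2)] There is a constant $b$ such that $\E|\Tr A_a^j|\le bj^b$ for all $a$, $j\ge1$ and $N$.
\item[(A3)] The list formed by $w_1,\dots,w_r$ and by the generators $x_a$ of the letters that are not Haar is admissible.
\end{itemize}
Haar letters satisfy (A1) and (A2). For one word in Haar letters, the only assumption is thus that it is neither trivial nor a proper power.

The determinants of the $W_i$ may be constrained: a commutator lies in $\SUN$. We therefore compare with matrices $Y_1,\dots,Y_r$ which, given the letters, are independent, with $Y_i$ uniform on the coset
\begin{equation}
\{U\in\UN:\ \det U=\det W_i\}.
\end{equation}
For one word $w$ in Haar letters, $Y$ is Haar distributed on $\SUN$ if all exponent sums of $w$ vanish, and on $\UN$ otherwise.

Our first result says that, on a macroscopic part of the circle, the eigenvalues remember nothing about the words and the letters except these determinants.

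\begin{theorem}\label{ThmTV}
Assume (A1)--(A3). There is $c>0$, depending only on $k$ and on the words, with the following properties.
\begin{enumerate}
\item Uniformly over Borel sets $E\subset\T$ with $|E|\le c$,
\begin{equation}\label{TV}
d_{TV}\Big(\big(\Xi_E(W_i)\big)_{i\le r},\ \big(\Xi_E(Y_i)\big)_{i\le r}\Big)\longrightarrow0\qquad(N\to\infty).
\end{equation}
\item If all letters are Haar, the distance in \eqref{TV} is $O(1/N)$.
\end{enumerate}
\end{theorem}

\begin{remark}
An arc of length $c$ contains about $cN$ eigenvalues, and \eqref{TV} applies to every event concerning them. When $Y$ is a CUE matrix, all limit laws for the CUE inside such an arc pass to $W$. This covers mesoscopic statistics on every scale, and statistics far below the mean spacing, such as the smallest gaps \cite{BB}. We do not prove \eqref{TV} for $E=\T$, and our constant $c$ is very small.
\end{remark}

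\begin{remark}\label{powers}
Proper powers must be excluded, but they are described by the theorem too. The preimage of $E$ under $\varphi\mapsto p\varphi$ has measure $|E|$, so $\Xi_E(W^p)$ is close in total variation to $\Xi_E(Y^p)$. For a CUE matrix $Y$, the spectrum of $Y^p$ is a superposition of $p$ independent CUE spectra \cite{Rains}.
\end{remark}

On the microscopic scale the determinants play no role.

\begin{corollary}\label{CorSine}
Assume (A1)--(A3), and let $(\alpha_N)$ be any sequence in $\T$. The eigenangles of $W_1,\dots,W_r$, centered at $\alpha_N$ and multiplied by $N$, converge jointly in law to $r$ independent sine processes, i.e. determinantal processes with kernel $\sin\pi(x-y)/\pi(x-y)$.
\end{corollary}

Our second result treats linear statistics on the whole circle, for the class of test functions used in \cite{BD}. For a real function $f$ on $\T$, the variance of $I_U(f)$ under the CUE is
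\begin{equation}\label{sN}
s_N(f)^2=\sum_{j\in\mathbb Z}\min(|j|,N)\,|\widehat f(j)|^2 .
\end{equation}
It stays bounded exactly when $f\in H^{1/2}$.

\begin{theorem}\label{ThmCLT}
Assume (A1)--(A3). Let $f_1,\dots,f_r$ be real functions of bounded variation, none of them almost everywhere constant. Then the variables
\begin{equation}
\frac{I_{W_i}(f_i)-N\int_0^1f_i(x)\,dx}{s_N(f_i)},\qquad 1\le i\le r,
\end{equation}
converge jointly in law to independent standard Gaussian variables, whether or not the $s_N(f_i)$ are bounded.
\end{theorem}

\begin{example}
Let $M_\sigma$ be the matrix of a permutation with the Ewens distribution of parameter $\theta>0$. The mean number of cycles of length $\ell\le N$ is $\theta\Psi_N(\ell)/\ell$ (see \cite[Section 7]{BD}), where
\[
\Psi_N(\ell)=\prod_{i=N-\ell+1}^N\frac{i}{\theta+i-1}\le\max(1,\ell/\theta).
\]
Hence $\E\Tr M_\sigma^j=\theta\sum_{\ell\mid j,\,\ell\le N}\Psi_N(\ell)\le(\theta+1)j^2$, and (A2) holds. If $\sigma,\tau$ and a Haar matrix $U$ are independent, our results apply to $M_\sigma\cdot UM_\tau U^{-1}$ and to $M_\sigma UM_\sigma^{-1}U^{-1}$. In these products each permutation matrix keeps its spectrum, and only the common basis is lost. This supports the explanation by localization given in \cite{BD}.
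\end{example}

\begin{example}
Consider any nontrivial word in $M_\sigma$ and independent Haar matrices. If it is conjugate to a power of $M_\sigma$, its linear statistics are those studied in \cite{BD}. Otherwise it is a power of a word satisfying (A3), and they are asymptotically Gaussian, because $I_{W^p}(f)=I_W(f(p\,\cdot))$. For $p=1$ the number of eigenvalues in a fixed proper arc has Gaussian fluctuations with variance $\pi^{-2}\log N$. Unlike for $M_\sigma$, this depends neither on $\theta$ nor on the arithmetic of the endpoints.
\end{example}

The reason behind these results can be stated briefly. A statistic that involves $m$ eigenvalues at a time expands in characters of $\UN$ whose ``width'' is at most $m$. Such characters may have arbitrarily large degree. But if $m\le cN$, their tensor products have very few irreducible components compared with their dimension. We show that, on any compact group, a character with this property has a small mean at a word that is not a proper power.

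The closest earlier work is on these means. Magee and de la Salle \cite{MdlS} proved that they decay like a power of the dimension for stable characters of $\UN$, whose degree is small compared with $N$, and Ta Shma \cite{TS} improved the exponent. Exterior powers are treated in \cite{AG}. General characters and the mixing of convolution powers of word measures are studied in \cite{AGL,Mix}. To reach the eigenvalue spacing one needs square-summable bounds for characters of degree $N$ and more. As in the Weingarten calculus \cite{CS,MP}, we start from the projections onto invariant tensors, but we never expand them in matchings. Our Lemma~\ref{three} is a simple analogue of the link between recoupling coefficients and strong subadditivity of entropy found in \cite{CSW}.

The paper is arranged as follows. Section~2 states a comparison theorem for statistics of order up to $c_0N$, from which everything else follows. Section~3 contains the estimates on characters of $\UN$, and Section~4 the bound on their means at words. The comparison theorem and Theorem~\ref{ThmTV} are proved in Section~5, and Corollary~\ref{CorSine} and Theorem~\ref{ThmCLT} in Section~6. The short Section~7 gives the expectation, the variance and the form factor for Haar letters.

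\section{Statistics of finite order and the comparison theorem}

We make two harmless reductions. Each $w_i$ is replaced by a cyclically reduced conjugate. All letters are conjugated by one independent Haar matrix; by (A1) they are then independent and all conjugation invariant. Neither step changes the spectra of the $W_i$.

Let $\F$ be the $\sigma$-field generated by the determinants of the Haar letters and the spectra of the other letters. Write $A_a=\zeta_a\tilde A_a$, where $\zeta_a$ is an $\F$-measurable $N$-th root of $\det A_a$. Given $\F$, the $\tilde A_a$ are independent. Each is Haar distributed on $\SUN$ if $A_a$ is Haar, and uniform on a conjugacy class of $\SUN$ otherwise. Moreover
\begin{equation}\label{phases}
W_i=\omega_i\,w_i(\tilde A),\qquad Y_i=\omega_i\,g_i,\qquad \omega_i=w_i(\zeta_1,\dots,\zeta_k),
\end{equation}
where the $g_i$ are Haar on $\SUN$, independent of each other and of $\F$.

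\subsection{Statistics of order $m$ and characters}

\begin{definition}
A function $F(U_1,\dots,U_r)$ has \emph{order $m$} if it is obtained by choosing $m$ distinct indices for each $U_i$, evaluating a bounded Borel function on $\T^{mr}$ (the \emph{kernel}) at the corresponding eigenangles, and summing over all choices.
\end{definition}

For $m\le N$, functions of lower order also have order $m$, and orders add under multiplication. A relation between integrals of $F$ and $|F|^2$ that holds for all trigonometric polynomial kernels holds for all kernels, since it is preserved by bounded pointwise limits. We use this without further comment.

The irreducible representations $V_\lambda$ of $\UN$ are indexed by non-increasing $\lambda\in\mathbb Z^N$. In terms of the eigenvalues $z_j$, their characters are
\begin{equation}\label{weyl}
\chi_\lambda=\frac{\det(z_j^{\xi_i})}{\det(z_j^{N-i})},\qquad \xi_i=\lambda_i+N-i .
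\end{equation}
We write $\dim\lambda$ for the dimension. Adding an integer to all entries of $\lambda$ multiplies $\chi_\lambda$ by a power of the determinant, and the classes of weights under this operation index the irreducible representations of $\SUN$. The $\xi_i$ outside $\{0,\dots,N-1\}$ are the \emph{particles} of $\lambda$. The elements of $\{0,\dots,N-1\}$ that are not among the $\xi_i$ are its \emph{holes}. There are as many holes as particles. The \emph{width}
\begin{equation}
\kappa(\lambda)=\min\{\kappa\ge0:\ \lambda_{\kappa+1}-\lambda_{N-\kappa}\le\kappa\}\le N/2
\end{equation}
depends only on the class of $\lambda$, and is the same for the dual representation.

\begin{lemma}\label{basic}
Let $F$ have order $m<N/2$.
\begin{enumerate}
\item[(i)] If its kernel is a trigonometric polynomial, $F$ is a finite linear combination of products $\prod_i\chi_{\lambda^i}(U_i)$ in which each $\lambda^i$ has at most $m$ particles. Such weights have width at most $m$.
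\item[(ii)] $\E[\,|F(Y)|^2\mid\F]\le(2m+1)^r\,\E_{\rm CUE}|F|^2$, where $\E_{\rm CUE}$ refers to independent Haar matrices in $\UN$.
\item[(iii)] If $V_\mu\subset V_\lambda\otimes V_\nu$, then $\kappa(\mu)\le\kappa(\lambda)+\kappa(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Multiply $F$ by the Vandermonde determinants. In each group of variables we get an antisymmetric Laurent polynomial whose monomials have at least $N-m$ exponents in $\{0,\dots,N-1\}$. Now use \eqref{weyl}. If $\lambda$ has $d^+$ particles above this interval and $d^-$ below it, then $\lambda_{d^++1}\le d^+$ and $\lambda_{N-d^-}\ge-d^-$. So $d^++d^-\le m$ gives $\lambda_{m+1}-\lambda_{N-m}\le m$.

(ii) If $\lambda$ and $\lambda+j$ both have at most $m$ particles, then $\{0,\dots,N-1\}$ and its translate by $j$ share at least $N-2m$ points, so $|j|\le2m$. Each class therefore contributes at most $2m+1$ weights in (i). On a coset of $\SUN$, characters in one class agree up to constants of modulus one, and characters in different classes are orthonormal. The Cauchy--Schwarz inequality concludes.

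(iii) Apply Weyl's inequalities $\mu_{i+j-1}\le\lambda_i+\nu_j$ for tensor products (see \cite{Ful}) to the three representations and to their duals.
\end{proof}

\subsection{The comparison theorem}

From now on
\begin{equation}
L=k+\sum_{i=1}^r|w_i|,\qquad\gamma=4^{-L}.
\end{equation}

\begin{theorem}\label{ThmGeneral}
Assume (A1)--(A3). There are $c_0\in(0,1/2)$ and $C$, depending only on $k$ and on the words, and events $\Omega_N\in\F$ with $\mathbb P(\Omega_N)\to1$, such that the following holds for large $N$.
\begin{enumerate}
\item On $\Omega_N$, every $F$ of order $m\le c_0N$ satisfies
\begin{equation}\label{compare}
\big|\E[F(W)\mid\F]-\E[F(Y)\mid\F]\big|\le\epsilon_N\,\E[\,|F(Y)|^2\mid\F]^{1/2},
\end{equation}
with $\epsilon_N=CN^{-\gamma/4}$.
\item If all letters are Haar, one can take for $\Omega_N$ the whole space, and $\epsilon_N=C/N$.
\end{enumerate}
\end{theorem}

The rate in (2) is optimal. For the commutator of two Haar matrices, $\E\Tr W=1/N$, while $\E\Tr Y=0$ and $\E|\Tr Y|^2=1$.

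\section{Estimates on the characters of the unitary group}

In this section each weight is normalized within its class by $\lambda_{\lceil N/2\rceil}=0$. Its positive entries, and the absolute values of its negative entries, then form two partitions $\lambda^+$ and $\lambda^-$ with at most $N/2$ rows each. Let $d^\pm$ be the sides of their Durfee squares. The number of particles is $d=d^++d^-$, and $d^\pm\le\kappa(\lambda)$ if $\kappa(\lambda)<N/2$. We set
\[
\Lambda=\log\dim\lambda,\qquad\psi(x)=N\log(1+x/N).
\]
The function $\psi$ is increasing, concave and subadditive, with $\min(x,N)\log2\le\psi(x)\le x$. For a particle $u$, let $\alpha(u)$ be its distance to $\{0,\dots,N-1\}$. For a hole $v$, let $\beta(v)=\min(v,N-1-v)$.

\subsection{Lower bounds on dimensions}

By Weyl's formula $\dim\lambda=\prod_{i<j}\big(1+\frac{\lambda_i-\lambda_j}{j-i}\big)$, the dimension does not decrease when a non-increasing vector is added to $\lambda$. In particular $\dim\lambda\ge\dim\lambda^\pm$, and $\dim\lambda\ge N$ if $\lambda\neq0$. Keeping only the factors with $i\le N/2<j$ in the formula for $\lambda^\pm$, we get
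\begin{equation}\label{dimlow}
\sum_i\psi(\lambda_i^\pm)\le2\log\dim\lambda^\pm\le2\Lambda .
\end{equation}
This gives a weak form of the bound of \cite{GLM} on the Witten zeta function.

\begin{lemma}\label{zeta}
For $s>0$ and $N\ge8/s$, we have $\sum_\lambda(\dim\lambda)^{-s}\le C(s)$, the sum being over normalized weights.
\end{lemma}

\begin{proof}
By \eqref{dimlow}, $(\dim\lambda)^{-s}\le\prod_{\pm}\prod_ie^{-s\psi(\lambda_i^\pm)/4}$. Summing over all pairs of partitions gives at most $\prod_{j\ge1}(1-e^{-s\psi(j)/4})^{-2}$. Finally $e^{-s\psi(j)/4}=(1+j/N)^{-sN/4}\le(1+sj/8)^{-2}$.
\end{proof}

\begin{lemma}\label{dims}
Let $\lambda\ne0$ have width at most $c_1N$, where $c_1\le1/20$. Then
\[
\sum_u\psi(\alpha(u))\le4\Lambda,\quad\ \sum_v\beta(v)\le6\Lambda,\quad\ d^2\le\frac{4\Lambda}{\log(1/5c_1)},\quad\ d\log N\le12\Lambda .
\]
\end{lemma}

\begin{proof}
The numbers $\alpha(u)$ are the $\lambda_i^\pm-i+1$, $i\le d^\pm$, so the first bound follows from \eqref{dimlow}. The holes lie at distances $(\lambda^\pm)'_j-j$, $j\le d^\pm$, from the two ends of $\{0,\dots,N-1\}$, where a prime denotes the conjugate partition \cite[I.(1.7)]{Mac}. The sum of these distances counts the boxes below the diagonals of $\lambda^\pm$. It is at most $\sum_\pm\sum_i\min(\lambda_i^\pm,N)\le4\Lambda/\log2\le6\Lambda$.

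Let $d_*=\max(d^+,d^-)$, and let $\nu$ be the corresponding partition. Any semistandard filling of the $d_*\times d_*$ square with entries at most $\lfloor N/2\rfloor$ extends to one of $\nu$ with entries at most $N$: repeat the last entry along each of the first $d_*$ rows, and fill row $d_*+i$ with $\lfloor N/2\rfloor+i$. The hook-content formula for the square then gives $\dim\nu\ge(N/5d_*)^{d_*^2}$, that is,
\[
\Lambda\ge d_*^2\log(N/5d_*)\ge d_*^2 .
\]
Since $d\le2d_*$ and $d_*\le c_1N$, the third bound follows. For the last one, $d\log N\le2d_*\log(N/5d_*)+2d_*\log(5d_*)\le2\Lambda+10\Lambda$.
\end{proof}

\subsection{Upper bounds on characters}

Let $e_j$ and $h_j$ be the elementary and complete symmetric functions of the eigenvalues. The next lemma comes from a version of Giambelli's formula.

\begin{lemma}\label{giambelli}
Let $\lambda$ be as in Lemma~\ref{dims}, and let $0<\delta\le1$. On $\UN$, the function $|\chi_\lambda|$ is bounded by a sum of at most $\exp(d^2+d\log(1/\delta)+6\delta\Lambda)$ products
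\[
\prod_{t=1}^d|e_{m_t}|\,|h_{j_t}|\qquad\text{with}\qquad\sum_{t=1}^d\big(\psi(m_t)+\psi(j_t)\big)\le16\Lambda .
\]
\end{lemma}

\begin{proof}
Let $q(x)=\sum_mq_mx^m$ be the characteristic polynomial. By unitarity, $|q_m|=|e_{N-m}|=|e_m|$. For $u\in\mathbb Z$ write $x^u\equiv\sum_{v=0}^{N-1}\varrho_{u,v}x^v$ modulo $q$. Substituting in \eqref{weyl} gives $\chi_\lambda=\pm\det(\varrho_{u,v})$, where $u$ runs over the particles and $v$ over the holes.

For $u\ge N$, the quotient of $x^u$ by $q$ is $\sum_{j\le u-N}h_jx^{u-N-j}$. Together with $\sum_i(-1)^ie_ih_{u-v-i}=0$, this gives
\[
\varrho_{u,v}=-\sum_{m\le v}q_m\,h_{u-N+m-v}=\sum_{m>v}q_m\,h_{u-N+m-v},
\]
where $h_j=0$ for $j<0$. Use the first sum if $\beta(v)=v$ and the second otherwise. Then $|\varrho_{u,v}|$ is at most a sum of $\beta(v)+1$ terms $|e_m||h_j|$ with $m\le\beta(v)$ and $j\le\alpha(u)+\beta(v)$. The same holds for $u<0$, on replacing the matrix by its inverse and $(u,v)$ by $(N-1-u,N-1-v)$.

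Expanding the determinant gives at most $d!\prod_v(\beta(v)+1)$ products, each with $\sum_t(\psi(m_t)+\psi(j_t))\le\sum_u\psi(\alpha(u))+2\sum_v\beta(v)$. Now use $\log(1+\beta)\le\delta\beta+\log(1/\delta)$ and Lemma~\ref{dims}.
\end{proof}

We call $U\in\UN$ \emph{$\delta$-regular} if $|e_j(U)|$ and $|h_j(U)|$ are at most $N^\delta e^{\delta\psi(j)}$ for all $j\ge0$. This depends only on the spectrum, and is unchanged when $U$ is multiplied by a scalar of modulus one.

\begin{proposition}\label{charbound}
For every $\eta>0$ and $L\ge1$ there are $\delta\in(0,1]$ and $c_1\in(0,1/20]$ such that, whenever $\kappa(\lambda)\le c_1N$,
\begin{enumerate}
\item[(i)] $|\chi_\lambda(U)|\le(\dim\lambda)^\eta$ for every $\delta$-regular $U$;
\item[(ii)] $\|\chi_\lambda\|_{L^{2L}(\SUN)}\le(\dim\lambda)^\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\lambda\ne0$. Take $\delta=\min(1,\eta/47)$. By Lemmas~\ref{giambelli} and \ref{dims}, a $\delta$-regular matrix satisfies
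\[
\log|\chi_\lambda(U)|\le d^2+d\log(1/\delta)+22\delta\Lambda+2\delta d\log N\le d^2\log(e/\delta)+46\delta\Lambda .
\]
The first term on the right is at most $\delta\Lambda$ if $c_1$ is small. This proves (i).

For (ii) we may integrate over $\UN$. Let $n=2dL$, so that $n\le\delta N$ if $c_1\le\delta/4L$. By Pieri's rule, the product $h_j^n$ is decomposed by adding $n$ horizontal strips of size $j$. Each strip lies in the first $n$ rows, and so can be chosen in at most $\binom{j+n}{n}$ ways. The squared $L^2$ norm of a character is the sum of its squared multiplicities, so $\|h_j\|_{2n}\le\binom{j+n}n$. The same holds for $e_j$, with columns in place of rows. With $T=n/\delta\in[n,N]$,
\[
\binom{j+n}n=\prod_{t=1}^n\Big(1+\frac jt\Big)\le\frac{T^n}{n!}\Big(1+\frac jT\Big)^n\le(e/\delta)^ne^{\delta\psi(j)} ,
\]
because $T\log(1+j/T)$ increases with $T$. H\"older's inequality for the $2d$ factors in Lemma~\ref{giambelli} now gives
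\[
\log\|\chi_\lambda\|_{2L}\le d^2\log(e/\delta)+22\delta\Lambda+4Ld^2\log(e/\delta).
\]
By Lemma~\ref{dims}, this is at most $23\delta\Lambda$ if $c_1$ is small.
\end{proof}

\begin{lemma}\label{regular}
A letter $A$ satisfying (A2) is $\delta$-regular with probability tending to one, for every $\delta\in(0,1]$.
\end{lemma}

\begin{proof}
Fix $J\ge2$ with $(1+J)^{\delta/2}\ge4e^2/\delta$. Cauchy's estimate for $\det(1+xA)$ and $\det(1-xA)^{-1}$ on the circle $|x|=t<1$ gives
\[
|e_j|,\,|h_j|\le t^{-j}\exp\sum_{i\ge1}|\Tr A^i|\,t^i/i .
\]
Take $t=(1+J)^{-\delta/J}$, so that $t^{-j}\le e^{\delta\psi(j)}$ for $j\le JN$, by concavity. The series has bounded expectation by (A2), so it is at most $\delta\log N$ with probability tending to one. This settles $j\le JN$.

For $j>JN$ we have $e_j=0$. By (A2), the empirical spectral measure converges in probability to the uniform measure. So, with probability tending to one, no point of the unit circle has more than $\delta N/2$ eigenvalues within distance $\delta/2$. Take $t=1-N/j$. For $|x|=t$, at most $\delta N/2$ of the factors $|1-xz_i|$ are then below $\delta/4$, and all are at least $N/j$. Hence
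\[
|h_j|\le e^{2N}(4/\delta)^N(j/N)^{\delta N/2}\le(1+j/N)^{\delta N}=e^{\delta\psi(j)}.\qedhere
\]
\end{proof}

\section{Bounds on the means of characters at words}

In this section $G$ is any compact group, with its Haar probability measure.

\begin{theorem}\label{ThmWord}
Let $w_1,\dots,w_r$ be an admissible list of cyclically reduced words of total length at most $L$. Let $\rho_1,\dots,\rho_r$ be irreducible unitary matrix representations of $G$, with characters $\chi_i$. Put $D=\max_i\dim\rho_i$ and $M=\max_i\int_G|\chi_i|^{2L}$. Then
\begin{equation}\label{wordbound}
\Big|\int_{G^k}\prod_{i=1}^r\chi_i(w_i(g))\,dg\Big|\le2L^2M^{L+1}D^{-\gamma},\qquad\gamma=4^{-L}.
\end{equation}
\end{theorem}

Since $M\ge1$, we may assume $D>1$. We will show that, up to a small error, the occurrences of any given subword jointly carry only representations of small dimension. This is proved by induction on the length of the subword. A long subword occurs only once, which forces the integral to be small.

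\subsection{The integral as a contraction of tensors}

Write each $w_i$ around an oriented circle with $|w_i|$ edges, and let $\Gamma$ be the disjoint union of these circles. A \emph{path} is a non-backtracking path in $\Gamma$, in either direction; it may wind several times. It reads a reduced word in the \emph{symbols} $x_a^{\pm1}$. Let $\Gamma_s$ be the set of paths reading $s$. We only consider nontrivial words $s$ with $\Gamma_s\neq\emptyset$. Let $\cS_\ell$ contain one word from each pair $\{s,s^{-1}\}$ of length $\ell$. Then $|\Gamma_s|\le L$ and $|\cS_\ell|\le L$.

To a path on the $i$-th circle attach $\rho_i$ if it follows the orientation, and $\bar\rho_i$ otherwise. Let $H_s$ be the tensor product of the representations attached to the paths in $\Gamma_s$. By H\"older's inequality its character has squared $L^2$ norm at most $M$, so
\begin{equation}\label{summands}
H_s\text{ is a sum of at most $M$ irreducible representations.}
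\end{equation}
Reversing paths identifies $H_{s^{-1}}$ with the space $H_s$, carrying the conjugate representation. If $s'$ is a subword of $s$ at a given position, restriction of paths embeds $\Gamma_s$ in $\Gamma_{s'}$. In this way operators on $H_s$ act on $H_{s'}$.

A \emph{system} $B$ is a family of matrices $B_s$ on $H_s$, for $|s|\in\{1,2\}$, with $B_{s^{-1}}=B_s^{\mathsf T}$. Whenever we change $B_s$, we change $B_{s^{-1}}$ accordingly. Put on each half-edge of $\Gamma$ an index running over the basis of the representation of its circle. A path of length one consists of two half-edges, and a path of length two passes through two half-edges at its middle vertex. In both cases we use the first as a row index and the second as a column index. Each choice of indices thus selects an entry of every $B_s$. Define
\[
Z(B)=\sum_{\text{indices}}\ \prod_{s\in\cS_1\cup\cS_2}(\text{selected entry of }B_s).
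\]
This does not depend on the choice of $\cS_1$ and $\cS_2$. Each index occurs in one matrix of length one and one of length two. The definition of the matrix product therefore gives the following \emph{sliding rule}, for symbols $y,y'$ and an operator $X$ on $H_{yy'}$:
\begin{itemize}
\item replacing $B_{yy'}$ by $XB_{yy'}$ has the same effect on $Z$ as replacing $B_y$ by $B_yX$;
\item replacing $B_{yy'}$ by $B_{yy'}X$ has the same effect on $Z$ as replacing $B_{y'}$ by $XB_{y'}$.
\end{itemize}

If $B_{x_a}$ is the action of $g_a$ on $H_{x_a}$, and the matrices of length two are identities, then $Z(B)=\prod_i\chi_i(w_i(g))$. Here we use $\rho(g^{-1})=\bar\rho(g)^{\mathsf T}$. The integral in \eqref{wordbound} is therefore $Z(B^{(1)})$, where $B^{(1)}_y$ is the orthogonal projection $P_y$ onto the invariant vectors of $H_y$, and $B_{yy'}^{(1)}=1$.

Below, $\|\cdot\|$ is the operator norm and $\|\cdot\|_1$ the trace norm.

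\begin{lemma}\label{contract}
\begin{enumerate}
\item[(i)] $|Z(B)|\le\prod_{y\in\cS_1}\|B_y\|_1\prod_{s\in\cS_2}\|B_s\|$.
\item[(ii)] Suppose that $B_y=f_yf_{y^{-1}}^{\mathsf T}$ for all symbols $y$, with unit vectors $f_y\in H_y$. Fix $s=yy'\in\cS_2$, and write $f_{y'}$ as a matrix $F$ with rows indexed by the basis of $H_s$. Then the factor $\|B_s\|$ in (i) can be replaced by $\|B_sF\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the singular value decomposition it suffices to prove (ii), since $\|F\|\le1$. The vector $f_y$ carries the indices of the initial half-edges of the paths in $\Gamma_y$. The matrix $B_{yy'}$ joins $f_{y^{-1}}$ to $f_{y'}$. These are two different arrays, because $yy'$ is reduced, and no other matrix of length two joins them.

Absorb each matrix of length two into one of the arrays that it joins, putting $B_s$ into $f_{y'}$. The sum becomes a contraction of arrays in which each index belongs to exactly two of them. Contract first the arrays at $y^{-1}$ and $y'$. The Euclidean norm of the result is at most that of the first array times the operator norm of the second. The latter is at most $\|B_sF\|$ times the norms of the other matrices absorbed there. Then keep contracting pairs of arrays along all their common indices. By Cauchy--Schwarz, Euclidean norms are submultiplicative at each step.
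\end{proof}

\subsection{Projections onto small representations}

Put $\tau=D^\gamma$ and $K_\ell=\tau^{2^\ell-2}$, so that
\begin{equation}\label{K}
K_{\ell-1}K_\ell^{-1/2}=\tau^{-1},\qquad K_1=1,\qquad K_{2L}<D .
\end{equation}
For $|s|\ge2$, let $Q_s$ be the orthogonal projection of $H_s$ onto the sum of its irreducible subrepresentations of dimension at most $K_{|s|}$. For $|s|=1$, let $Q_s=P_s$. Then $Q_{s^{-1}}=Q_s^{\mathsf T}$, and $\rank Q_s\le MK_{|s|}$ by \eqref{summands}. We need two facts.
\begin{itemize}
\item[(a)] Two such projections commute if they act on disjoint or nested sets of tensor factors. Indeed, in the nested case the one on the smaller set commutes with the action of $G$ on the larger set, and the other is a weighted average of that action.
\item[(b)] Let $|s|\ge2$. If $T\ge0$ commutes with $G$ on $H_s$ and $Q_sT=0$, then $\|T\|\le\Tr T/K_{|s|}$. Indeed, each eigenspace of $T$ with nonzero eigenvalue is invariant and lies in the range of $1-Q_s$, so it has dimension larger than $K_{|s|}$.
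\end{itemize}

Let $s^-$ and $s^+$ be the words obtained from $s$ by deleting its last and its first symbol.

\begin{lemma}\label{three}
Let $|s|=\ell\ge3$, and let $s'$ be a subword of $s$, at a given position, containing neither its first nor its last symbol. As operators on $H_{s'}$,
\[
\|Q_{s^-}(1-Q_s)Q_{s^+}\|\le M/\tau .
\]
\end{lemma}

\begin{proof}
Inside $\Gamma_{s'}$ we have $\Gamma_{s^-}\cap\Gamma_{s^+}=\Gamma_s$. So we can write $H_{s^-}=X^-\otimes H_s$ and $H_{s^+}=H_s\otimes X^+$, and work on $X^-\otimes H_s\otimes X^+$. By (a), $R^\pm=Q_{s^\pm}(1-Q_s)$ is an orthogonal projection on $H_{s^\pm}$. It commutes with $G$ and has rank at most $MK_{\ell-1}$. Its partial trace $T^\pm$ over $X^\pm$ satisfies the hypotheses of (b), and $\Tr T^\pm\le MK_{\ell-1}$. The operator in the statement is $R^-R^+$. Bounding its norm by its Hilbert--Schmidt norm,
\[
\|R^-R^+\|^2\le\Tr(R^-R^+)=\Tr(T^-T^+)\le\|T^-\|\Tr T^+\le\frac{(MK_{\ell-1})^2}{K_\ell}.
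\]
We conclude by \eqref{K}.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmWord}}

The \emph{center} of a word is its middle symbol, or its two middle symbols if its length is even. For $|z|\in\{1,2\}$, let $B_z^{(\ell)}$ be the product of the $Q_s$ over all words $s$ with center $z$ and $|s|\le\ell$. The corresponding subsets $\Gamma_s\subset\Gamma_z$ are nested or disjoint, so the factors commute. This defines systems $B^{(\ell)}$, and $B^{(1)}$ is the one introduced above.

\emph{Step 1: $Z(B^{(2L)})=0$.} A path reads an initial segment of $uuu\cdots$, where $u$ is a cyclic rotation of some $w_i^{\pm1}$. If two paths of length $2L$ read the same word, then the corresponding $u$ and $u'$ are powers of a common word, by the theorem of Fine and Wilf \cite{FW}. They are not proper powers, so $u=u'$. By admissibility the paths lie on the same circle. They have the same direction, since no nontrivial element of a free group is conjugate to its inverse. They have the same starting point, since $w_i$ is not a proper power. Thus each word of length $2L$ is read by only one path. Choose such a word $s$ on a circle with $\dim\rho_i=D$. Then $H_s$ is irreducible of dimension $D>K_{2L}$, so $Q_s=0$.

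We pass from $B^{(1)}$ to $B^{(2L)}$ by inserting the projections $Q_s$, $s\in\cS_\ell$, one at a time, for $\ell=2,\dots,2L$ in turn. There are at most $2L^2$ insertions. Let $B$ be the system just before $Q_s$ is inserted, and let $z$ be the center of $s$. The insertion changes $Z$ by $-Z(B')$, where $B'$ is $B$ with $B_z$ replaced by $B_z(1-Q_s)$. It remains to prove that
\begin{equation}\label{step}
|Z(B')|\le M^{L+1}/\tau .
\end{equation}
All matrices in $B$ and $B'$ are orthogonal projections, and those of length one have rank at most $M$.

\emph{Step 2: the case $\ell=2$.} Here $s=yy'$, $B'_s=1-Q_s$, and the matrices of length one are the projections onto invariants. Expand them in orthonormal bases of invariant vectors. This gives at most $M^L$ systems as in Lemma~\ref{contract}(ii), in which $f_{y'}$ is invariant. Therefore $FF^*$ commutes with $G$ on $H_s$, and it has trace one. By (b),
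\[
\|(1-Q_s)F\|^2=\|(1-Q_s)FF^*(1-Q_s)\|\le1/K_2=\tau^{-2},
\]
and \eqref{step} follows.

\emph{Step 3: the case $\ell\ge3$.} The projections $Q_{s^-}$ and $Q_{s^+}$ have already been inserted. If $\ell$ is odd, let $y_-zy_+$ be the three middle symbols of $s$. Then $s^-$ has center $y_-z$ and $s^+$ has center $zy_+$, so
\[
B'_{y_-z}=B'_{y_-z}Q_{s^-},\qquad B'_{zy_+}=Q_{s^+}B'_{zy_+}.
\]
If $\ell$ is even and $z=yy'$, then $s^-$ has center $y$ and $s^+$ has center $y'$, so
\[
B'_y=B'_yQ_{s^-},\qquad B'_{y'}=Q_{s^+}B'_{y'} .
\]
In this case both $s^\pm$ contain $z$, because $\ell\ge4$. In either case, the sliding rule shows that $Z(B')$ is unchanged if we replace $B_z'$ by $Q_{s^-}B_z(1-Q_s)Q_{s^+}$ and keep the other matrices.

Each factor of $B_z$ is some $Q_{\tilde s}$ with center $z$. If $|\tilde s|\le\ell-2$, then $\Gamma_{s^-}$ is contained in $\Gamma_{\tilde s}$ or disjoint from it. If $|\tilde s|=\ell$, then $\Gamma_{\tilde s}$ is contained in $\Gamma_{s^-}$ or disjoint from it. By (a), $Q_{s^-}$ commutes with $B_z$, and the new matrix is
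\[
B_z\,Q_{s^-}(1-Q_s)Q_{s^+}.
\]
By Lemma~\ref{three}, its operator norm and its trace norm are at most $M/\tau$ times those of $B_z$. Lemma~\ref{contract}(i) now gives \eqref{step}. \qed

\section{Proof of Theorem~\ref{ThmGeneral} and Theorem~\ref{ThmTV}}

\subsection{Proof of Theorem~\ref{ThmGeneral}}

Take $\eta=\gamma/(14L^3)$, let $\delta$ and $c_1$ be given by Proposition~\ref{charbound}, and put $c_0=c_1/L$. Let $\mathcal J$ index the letters that are not Haar, and let $\Omega_N$ be the event that they are all $\delta$-regular. By Lemma~\ref{regular}, $\mathbb P(\Omega_N)\to1$. We work on $\Omega_N$, with $G=\SUN$.

Let $\bl=(\lambda^1,\dots,\lambda^r)$ be normalized weights of width at most $c_0N$, not all zero. Put $D=\max_i\dim\lambda^i\ge N$ and
\[
\widehat w(\bl)=\E\Big[\prod_i\chi_{\lambda^i}(w_i(\tilde A))\ \Big|\ \F\Big].
\]
As a function of $g_a$, the product $\prod_i\chi_{\lambda^i}(w_i(g))$ is a linear combination of matrix entries of the representation $H_{x_a}$ of Section~4. The average of such a function $\phi$ over the conjugacy class of $\tilde A_a$ is $\sum_\mu\chi_\mu(\tilde A_a)\int\phi\,\bar\chi_\mu$, where $\mu$ runs over the distinct constituents of $H_{x_a}$. Hence
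\begin{equation}\label{expand}
\widehat w(\bl)=\sum_{(\mu^a)_{a\in\mathcal J}}\ \prod_{a\in\mathcal J}\chi_{\mu^a}(\tilde A_a)\int_{G^k}\prod_i\chi_{\lambda^i}(w_i(g))\prod_{a\in\mathcal J}\bar\chi_{\mu^a}(g_a)\,dg .
\end{equation}
Each $\mu^a$ has dimension at most $D^L$, and width at most $c_1N$ by Lemma~\ref{basic}(iii). By (A3), Theorem~\ref{ThmWord} applies to each integral, and by Proposition~\ref{charbound}(ii) its constant $M$ is at most $D^{2L^2\eta}$. By \eqref{summands} the same quantity bounds the number of choices for each $\mu^a$. Finally $|\chi_{\mu^a}(\tilde A_a)|\le D^{L\eta}$ by Proposition~\ref{charbound}(i). Since $k\le L$,
\begin{equation}\label{decay}
|\widehat w(\bl)|\le2L^2D^{7L^3\eta-\gamma}=2L^2D^{-\gamma/2}.
\end{equation}
For $R\ge N$, Lemma~\ref{zeta} then gives
\begin{equation}\label{tail}
\sum_{\bl:\,D\ge R}|\widehat w(\bl)|^2\le4L^4R^{-\gamma/2}\Big(\sum_\lambda(\dim\lambda)^{-\gamma/2r}\Big)^r\le CR^{-\gamma/2}.
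\end{equation}

Let $F$ have order $m\le c_0N$ and a trigonometric polynomial kernel. By Lemma~\ref{basic}(i), on $G^r$ we can write
\[
F(\omega_1g_1,\dots,\omega_rg_r)=\sum_{\bl}c_{\bl}\prod_i\chi_{\lambda^i}(g_i),
\]
with normalized weights of width at most $c_0N$. By \eqref{phases}, $\E[F(Y)\mid\F]$ is the constant term, and $\E[\,|F(Y)|^2\mid\F]=\sum|c_{\bl}|^2$. The difference in \eqref{compare} is $\sum_{\bl\ne0}c_{\bl}\widehat w(\bl)$. The Cauchy--Schwarz inequality and \eqref{tail} with $R=N$ prove the first statement.

Suppose now that all letters are Haar. By \eqref{tail}, the terms with $D\ge N^{4/\gamma}$ contribute $O(N^{-2})$ to $\sum|\widehat w(\bl)|^2$. If $\dim\lambda<N^{4/\gamma}$, then \eqref{dimlow} shows that $\lambda^\pm$ has $n=O(\log N)$ boxes. The hook-content formula gives $\dim\lambda^\pm\ge((N-n)/n)^n\ge N^{n/2}$, so $n\le8/\gamma$. Only boundedly many tuples of pairs of partitions remain.

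For each such pair, $\chi_\lambda(U)$ is a polynomial in the $\Tr U^j$, $j\neq0$, that does not depend on $N$ \cite{Koike}. Polynomials of degree less than $N$ in the entries and their conjugates have the same integrals over $\SUN$ and $\UN$. By the Weingarten formula \cite{CS}, $\widehat w(\bl)$ is thus a rational function of $N$ for large $N$. It tends to zero by \eqref{decay}, so it is $O(1/N)$. This proves the second statement. \qed

\subsection{Proof of Theorem~\ref{ThmTV}}

Put $m=\lfloor c_0N\rfloor$ and $c=c_0/(100r)$, and let $|E|\le c$. For matrices $U_1,\dots,U_r$, let $\mathcal X$ be the set of pairs $(i,j)$ with $\varphi_j(U_i)\in E$, and let $n=|\mathcal X|$. Each subset of $\mathcal X$ defines an $r$-tuple of finite configurations in $E$. Let $\Phi$ be a measurable function of such tuples with $|\Phi|\le1$. By inclusion--exclusion,
\[
\Phi(\mathcal X)=\sum_{S\subset\mathcal X}\Phi^*(S),\qquad\Phi^*(S)=\sum_{T\subset S}(-1)^{|S\setminus T|}\Phi(T),\qquad|\Phi^*(S)|\le2^{|S|}.
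\]
Let $\Phi_m$ be the first sum restricted to $|S|\le m$. It has order $m$, and equals $\Phi$ when $n\le m$. When $n>m$ we have $\binom nj\le\binom nm\binom mj$ for $j\le m$, so $|\Phi_m|\le3^m\binom nm$. In all cases
\[
|\Phi-\Phi_m|\le R:=4^m\binom nm,
\]
and $R$ also has order $m$.

For independent CUE matrices, $n$ is a sum of independent Bernoulli variables with total mean $rN|E|$, as for any determinantal projection process \cite{HKPV}. Since $\binom nm\le8^{-m}9^n$,
\[
\E_{\rm CUE}R^2\le4^{-m}\,\E_{\rm CUE}81^n\le4^{-m}e^{80rcN}\le4e^{-c_0N/2}.
\]
By Lemma~\ref{basic}(ii), $\|R\|:=\E[R(Y)^2\mid\F]^{1/2}$ is exponentially small in $N$, uniformly in $E$ and in the conditioning. Apply \eqref{compare} to $\Phi_m$, whose norm is at most $1+\|R\|$, and to $R$. On $\Omega_N$ we obtain
\[
\big|\E[\Phi(W)\mid\F]-\E[\Phi(Y)\mid\F]\big|\le\epsilon_N+2(1+\epsilon_N)\|R\| .
\]
The distance in \eqref{TV} is therefore $O(\epsilon_N+\mathbb P(\Omega_N^c))$, which proves both statements. \qed

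\section{Proof of Corollary~\ref{CorSine} and Theorem~\ref{ThmCLT}}

Since $\mathbb P(\Omega_N)\to1$, we may condition on $\F$ and work on $\Omega_N$. All estimates below are uniform in this conditioning, which we drop from the notation.

\subsection{Proof of Corollary~\ref{CorSine}}

We first compare a coset with the CUE. Let $F(U)$ have order $m<N/2$ and kernel $g$. Its mean on the coset $\{\det U=\zeta\}$ is
\begin{equation}\label{coset}
\sum_{|j|\le m}\zeta^j\,\E_{\rm CUE}[F\det{}^{-j}],\quad\text{and}\quad\big|\E_{\rm CUE}[F\det{}^{-j}]\big|\le(m!)^2N^{m-|j|}\|g\|_{L^1}.
\end{equation}
Indeed, the $\E_{\rm CUE}[F\det^{-j}]$ are the Fourier coefficients of this mean as a function of $\zeta$. By Weyl's integration formula, they equal
\[
\frac1{(N-m)!}\int_{\T^N}g(\varphi_1,\dots,\varphi_m)\,\det(z_t^{i})_{0\le i<N}\ \overline{\det(z_t^{i+j})}_{0\le i<N}\ d\varphi ,
\]
where $z_t=e^{2i\pi\varphi_t}$. Expand both determinants. Integration over the last $N-m$ variables forces their exponents to agree. This leaves no term if $|j|>m$, and $\binom{N-|j|}{m-|j|}(N-m)!\,(m!)^2$ terms otherwise, which gives \eqref{coset}.

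Now let $F=\prod_iF_i(U_i)$, where $F_i$ has fixed order $m_i$, and its kernel is a continuous compactly supported function of the variables $N(\varphi-\alpha_N)$. This kernel has $L^1$ norm $O(N^{-m_i})$, so \eqref{coset} gives $\E F(Y)=\E_{\rm CUE}F+O(1/N)$. The number of CUE eigenvalues in an arc of length $O(1/N)$ has bounded moments. Hence $\E|F(Y)|^2=O(1)$ by Lemma~\ref{basic}(ii), and \eqref{compare} gives $\E F(W)=\E_{\rm CUE}F+o(1)$. The joint correlation measures therefore converge to those of independent sine processes. These determine the law, and the corollary follows. \qed

\subsection{Proof of Theorem~\ref{ThmCLT}}

We use the formulas of Diaconis and Shahshahani in the form given in \cite[Theorem 2.1]{DE}. Under the CUE, the $\Tr U^j$, $j\ge1$, are orthogonal with variances $\min(j,N)$, which gives \eqref{sN}. Moreover, a monomial in these traces and their conjugates, of total degree at most $N$ in the matrix entries, has the same mean as for independent standard complex Gaussian variables multiplied by $\sqrt j$. If the degree is less than $N$, the mean is also the same on every coset of $\SUN$.

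Let $f$ be one of the $f_i$, and write $s=s_N(f)$. Then $\widehat f(j)=O(1/|j|)$, so $s^2=O(\log N)$, and $s$ is bounded away from zero. Let $J=\lfloor N/\vartheta_N\rfloor$, and split
\[
X:=I_U(f)-N\int_0^1f=X'+X'',\qquad X'=\sum_{0<|j|\le J}\widehat f(j)\Tr U^j .
\]
We choose $\vartheta_N\to\infty$ slowly enough that $J\to\infty$ and, for each $f_i$,
\begin{equation}\label{high}
\E_{\rm CUE}(X'')^2=\sum_{|j|>J}\min(|j|,N)|\widehat f(j)|^2=o(s^2).
\end{equation}
This is possible. If $s$ is bounded, the sum is at most the tail of a convergent series. If $s\to\infty$, we use that the sum is $O(\log\vartheta_N)$.

For large $N$, each fixed mixed moment of the $X_i'(Y_i)/s_N(f_i)$ is that of independent centered Gaussian variables, whose variances tend to one by \eqref{high}. A fixed monomial in these variables thus has bounded order and bounded $L^2$ norm. By \eqref{compare}, the mixed moments of the $X_i'(W_i)/s_N(f_i)$ converge to those of independent standard Gaussian variables.

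It remains to show that $X''(W)/s\to0$ in $L^2$. The number of CUE eigenvalues in an arc is a sum of independent Bernoulli variables. Its variance is $O(\log N)$, uniformly in the arc, by \eqref{sN}. Its centered $L^4$ norm is therefore $O(\sqrt{\log N})$. Up to a constant and a null set, $f$ is an integral of indicators of arcs against a finite signed measure. So $\E_{\rm CUE}X^4=O(\log^2N)$ by Minkowski's inequality. The same bound holds for $X'$, and hence for $X''$. Now apply \eqref{compare} to $(X'')^2$, and Lemma~\ref{basic}(ii) to $X''$ and $(X'')^2$:
\[
\E X''(W)^2\le3\,\E_{\rm CUE}(X'')^2+O(\epsilon_N\log N)=o(s^2).
\]
This completes the proof. \qed

\section{The expectation and the variance}

For Haar letters there is no exceptional event, and the comparison theorem also controls moments. The mean has no analogue of the trapezoidal correction found in \cite{BD}. The form factor agrees with that of the CUE at all times, including those beyond $N$.

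\begin{proposition}
Let $W$ be a nontrivial word in Haar letters that is not a proper power, and let $f$ be as in Theorem~\ref{ThmCLT}. Then
\[
\E I_W(f)=N\int_0^1f(x)\,dx+O\big(s_N(f)/N\big),\qquad\Var I_W(f)\sim s_N(f)^2,
\]
and, uniformly in $j\ge1$,
\[
\E|\Tr W^j|^2=\min(j,N)\,\big(1+O(1/N)\big).
\]
\end{proposition}

\begin{proof}
For $m=1$, the computation leading to \eqref{coset} leaves a single term for each of $j=\pm1$, of modulus $|\widehat f(N)|$. So the mean of $X$ on any coset is $O(1/N)$. The first claim follows from \eqref{compare} and Lemma~\ref{basic}(ii). The second follows from the $L^2$ estimates on $X'$ and $X''$ in Section~6.2.

The function $F=|\Tr U^j|^2$ has order two and is invariant under scalars, so it has the same law on every coset as under the CUE. By \cite{Rains}, $\Tr U^j$ is distributed under the CUE as a sum of $n=\min(j,N)$ independent traces of Haar matrices. Each is rotation invariant, with second moment one and fourth moment at most two. Hence $\E_{\rm CUE}F=n$ and $\E_{\rm CUE}F^2\le2n^2$, and \eqref{compare} gives the last claim.
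\end{proof}

\end{document}
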